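\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\fc}{{\mathfrak c}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}

\title[Fr\"oberg's Conjecture and Level Algebras]{Fr\"oberg's Conjecture and Relatively Compressed Level Algebras of Large Socle Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

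\begin{abstract}
Finding the Hilbert function of a level algebra of type $t$ that is relatively compressed with respect to a general complete intersection of type $(d_1,\dots,d_n)$ amounts to Fr\"oberg's conjecture for the degrees $d_1,\dots,d_n,D,\dots,D$, where $D$ occurs $t$ times. We prove this case of the conjecture whenever $D\ge\max d_i$ and the socle degree exceeds a bound depending only on $n$ and $t$. The $d_i$ are otherwise arbitrary, and so is the characteristic.

We first show that the Koszul homology modules of such forms live in essentially disjoint intervals of degrees. This gives the conjecture away from the degree where the quotient should vanish. We then settle the remaining degrees by specializing to forms with many common zeros.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be an infinite field, let $R=k[x_1,\dots,x_n]$, and let $\fc\subset R$ be a complete intersection. A graded Artinian quotient of $R/\fc$ is \emph{level} of type $t$ and socle degree $s$ if its socle is $k(-s)^t$. It is \emph{relatively compressed} with respect to $\fc$ if no other such quotient has greater length. For $\fc=0$ the Hilbert function of these algebras was found by Iarrobino \cite{Ia} and by Fr\"oberg and Laksov \cite{FL}. Migliore, Mir\'o-Roig and Nagel \cite{MMN} asked for it when $\fc$ is general. They showed that the naive answer can be wrong, and that linkage turns the question into a case of the following conjecture.

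\begin{conjecture}[Fr\"oberg \cite{Fr}]
If $I\subset R$ is generated by general forms of degrees $d_1,\dots,d_r$, then the Hilbert series of $R/I$ is obtained from $\prod_i(1-z^{d_i})/(1-z)^n$ by deleting the first term with non-positive coefficient and all later terms.
\end{conjecture}

The conjecture is known for $r\le n$, for $n=2$ \cite{Fr}, for $n=3$ \cite{An}, and for $r=n+1$ in characteristic zero \cite{St,Wat}. The last case gives the Hilbert function of relatively compressed Gorenstein algebras \cite[Theorem 4.16]{IK}. The case $n=4$ has been treated very recently; see the introduction of \cite{JLMO}. For more variables and $r\ge n+2$, the known results mostly concern degrees close to those of the generators, or large numbers of generators \cite{HL,Au,MM,Ne,BC,BDL}. For six forms of the same large degree in four variables, Wang \cite{Wan} gives explicit forms with the predicted Hilbert function outside a window of degrees.

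Our main result applies to any number of variables and any number of forms.

\begin{theorem}\label{main}
For all $n\ge2$ and $t\ge1$ there is an integer $s_0(n,t)$ with the following property. Let $k$ be any infinite field, and let $1\le d_1\le\dots\le d_n\le D$ be integers such that
\[
s:=\sum_{i=1}^n(d_i-1)-D\ \ge\ s_0(n,t).
\]
Then Fr\"oberg's conjecture holds for $n+t$ general forms of degrees $d_1,\dots,d_n,D,\dots,D$.
\end{theorem}

In particular, for fixed $n$ and $r$ the conjecture holds for $r$ forms of the same sufficiently large degree. But the theorem does not require the degrees to be close to one another, or even all to be large. It answers the question of \cite{MMN} in the following range.

\begin{corollary}\label{level}
Let $\fc$ be a general complete intersection of type $d_1\le\dots\le d_p$. Let $A$ be level of type $t$ and socle degree $s\ge s_0(n,t)$, and relatively compressed with respect to $\fc$.
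\begin{itemize}
\item[(i)] If $p\le n-2$, then $h_A(i)=\min\{h_{R/\fc}(i),\ t\cdot h_{R/\fc}(s-i)\}$.
\item[(ii)] If $p=n$ and $s<\sum_{i<n}(d_i-1)$, put $T=\sum_{i\le n}(d_i-1)$. Then $h_A(i)=h_{R/\fc}(i)-b_{T-i}$, where $\sum b_jz^j$ is Fr\"oberg's series for the degrees $d_1,\dots,d_n$ and $t$ copies of $T-s$.
\end{itemize}
\end{corollary}

Thus the bound of \cite[Lemma 2.13]{MMN} is attained in case (i).

In Section \ref{sec-num} we let the degrees grow and describe the limit of the Euler characteristic of the Koszul complex. It consists of log-concave pieces of alternating sign.

Section \ref{sec-growth} contains two tools. The first says that if every subspace of a graded piece of a module generates a substantially larger subspace in a later degree, then general forms, and even their powers, act injectively. It is modelled on the use of Wong sequences to compare the commutative and non-commutative ranks of a space of matrices \cite{IKQS,BJP}. The second is a linear algebra version of the log-concavity argument in Harper's product theorem for posets \cite{Ha}.

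In Section \ref{sec-Koszul} we use these tools to show that each log-concave piece corresponds to a single Koszul homology module. We need this only for $H_0$ and $H_1$, but the induction involves all of them.

A window of degrees remains, in which $H_0$ ends and $H_1$ begins. In Section \ref{sec-points} we close it by making the forms vanish at many points. The points are placed on hyperplanes, as in the m\'ethode d'Horace \cite{Hi}, and are removed again by means of Rado's theorem on transversals \cite{Ra}. Section \ref{sec-appl} contains the proofs of Theorem \ref{main} and Corollary \ref{level}.

\section{The expected Hilbert function for large degrees}\label{sec-num}

Hilbert functions do not change under field extension, so we take $k$ algebraically closed. The following conventions hold until the end of the paper.

\begin{notation}\label{nota}
Put $m=n-1$. We consider sequences of situations indexed by integers $d\to\infty$. The numbers $n$ and $r$ are fixed, while the field, the degrees and the modules may depend on $d$. For a sequence of integers $j$ we write $j\approx\tau$ if $j/d\to\tau$.

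Greek letters used as degrees refer to this scale. A statement holds \emph{in degree $\tau$} if, for every sequence $j\approx\tau$, it holds in degree $j$ for $d\gg0$. By a diagonal argument there is then an $\eta>0$ such that, for $d\gg0$, it holds for all $j$ with $|j/d-\tau|\le\eta$. Likewise, estimates that hold along all sequences hold uniformly on compact sets.
\end{notation}

\begin{definition}
A \emph{type} $(n;\delta_1,\dots,\delta_r)$ consists of integers $r\ge n\ge1$ and real numbers $0<\delta_1\le\dots\le\delta_r$ such that $\delta_{n+1}=\dots=\delta_r$. We put $c=r-n$, and $\Delta=\delta_r$ if $c\ge1$. Forms $f_1,\dots,f_r\in R$ are \emph{of this type} if their degrees $d_1\le\dots\le d_r$ satisfy $d_i\approx\delta_i$.
\end{definition}

The Euler characteristic of their Koszul complex, divided by $d^m$, is described in the limit by
\[
\Phi(\tau)=\frac1{m!}\sum_{J\subset\{1,\dots,r\}}(-1)^{|J|}\Big(\tau-\sum_{i\in J}\delta_i\Big)_+^m .
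\]
Let $n\ge2$ and write $\delta=\delta_1$. Deleting $\delta_1$ gives a type $(n-1;\delta_2,\dots,\delta_r)$, whose data we mark with a bar. If $c\ge1$ it also gives a type $(n;\delta_2,\dots,\delta_r)$, whose data we mark with a hat. Then
\[
\Phi(\tau)=\int_{\tau-\delta}^\tau\bar\Phi=\hat\Phi(\tau)-\hat\Phi(\tau-\delta),\qquad \hat\Phi'=\bar\Phi .
\]

\begin{lemma}\label{num}
There are numbers $0=\alpha_0<\beta_0\le\alpha_1<\dots\le\alpha_c<\beta_c$ with the following properties.
\begin{itemize}
\item[(i)] $\Phi$ vanishes outside the intervals $[\alpha_a,\beta_a]$. On $(\alpha_a,\beta_a)$ the function $h_a=(-1)^a\Phi$ is positive and log-concave. We extend $h_a$ by zero.
\item[(ii)] $\beta_a-\alpha_a\ge\delta_1$, with strict inequality if $n\ge2$.
\item[(iii)] For $0<\delta'\le\delta_1$, the ratio $h_a(\tau)/h_{a-1}(\tau-\delta')$ is non-decreasing on the interval where both terms are positive.
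\end{itemize}
\end{lemma}

\begin{proof}
For $n=1$ the intervals are $(a\Delta,a\Delta+\delta_1)$, and $h_a$ is constant there. For $c=0$, $\Phi$ is a convolution of characteristic functions of intervals, and convolution preserves log-concavity. So let $n\ge2$ and $c\ge1$, and use induction on $r$.

Each of the $c$ continuous functions $\hat h_a$ rises from zero and returns to zero. The derivative $\bar\Phi$ of $\hat\Phi$ is nonzero on exactly $c+1$ intervals, with alternating signs. Hence
\begin{equation}\label{inter1}
\hat\alpha_a<\bar\beta_a\le\bar\alpha_{a+1}<\hat\beta_a,\qquad \hat\beta_{a-1}=\hat\alpha_a .
\end{equation}
Moreover $\hat h_a$ increases strictly up to $\bar\beta_a$, is constant up to $\bar\alpha_{a+1}$, and then decreases strictly. Its support is longer than $\delta$. So there are numbers $\beta_a$ and $\alpha_{a+1}$ with
\begin{equation}\label{inter2}
\max(\hat\alpha_a+\delta,\bar\beta_a)<\beta_a\le\alpha_{a+1}<\min(\hat\beta_a,\bar\alpha_{a+1}+\delta)
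\end{equation}
such that $\hat h_a(\tau)-\hat h_a(\tau-\delta)$ is positive on $(\hat\alpha_a,\beta_a)$, zero on $[\beta_a,\alpha_{a+1}]$, and negative on $(\alpha_{a+1},\hat\beta_a+\delta)$. With $\beta_c=\hat\beta_{c-1}+\delta$, this gives (ii) and the signs in (i).

Put $\bar\beta_{-1}=-\infty$ and $\bar\alpha_{c+1}=\infty$. The points $\bar\beta_{a-1}+\delta\le\bar\alpha_{a+1}$ divide $(\alpha_a,\beta_a)$ into open \emph{left}, \emph{middle} and \emph{right parts}, some of which may be empty. On the middle part $h_a(\tau)=\int_{\tau-\delta}^\tau\bar h_a$, which is log-concave.

For the right part we make the following claim. \emph{If $\bar\alpha_{a+1}\le\tau<\tau'<\beta_a$, then there are $x\in[\hat\alpha_a,\bar\beta_a)$ with $x>\tau'-\delta$, and $z\in(\tau',\hat\beta_a]$, such that}
\begin{equation}\label{water}
\hat h_a(x)=\hat h_a(z),\qquad
\frac{\int_{\tau'}^z\bar h_{a+1}}{\int_\tau^z\bar h_{a+1}}
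=\frac{\int_{\tau'-\delta}^x\bar h_a}{\int_{\tau-\delta}^x\bar h_a}
=\frac{h_a(\tau')}{h_a(\tau)} .
\end{equation}
Let $H=(-1)^a\hat\Phi$ and $y_0=\max(0,H(\tau'-\delta))$. For $y_0\le y<H(\tau')$ choose $x$ and $z$ with $H(x)=H(z)=y$. On $[\tau,\tau']$ we have
\begin{equation}\label{sum}
h_a(\sigma)=\int_\sigma^z\bar h_{a+1}+\int_{\sigma-\delta}^x\bar h_a ,
\end{equation}
the two summands being $H(\sigma)-y$ and $y-H(\sigma-\delta)$. As $y\to H(\tau')$, the first ratio in \eqref{water} tends to zero and the second does not. At $y=y_0$ the second ratio is zero if $H(\tau'-\delta)\ge0$. Otherwise it is at most the first, by (iii) for $\hat\Phi$. So the two ratios agree for some $y$, and the claim follows from \eqref{sum}.

The summands in \eqref{sum} are log-concave and change by the same factor between $\tau$ and $\tau'$. Hence $\log h_a$ lies above its chord on $[\tau,\tau']$, and $h_a$ is log-concave on the right part. The left part follows from the symmetry $\Phi(\sum\delta_i-\tau)=(-1)^c\Phi(\tau)$. At the dividing points, $h_a'(\tau)=(-1)^a(\bar\Phi(\tau)-\bar\Phi(\tau-\delta))$ is continuous if $n\ge3$, and can only jump downwards if $n=2$. This proves (i).

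For (iii), put $\kappa=\Phi'/\Phi$ and $\hat\kappa=\hat\Phi'/\hat\Phi$, ignoring the finitely many points of non-differentiability. On $(\alpha_a,\beta_a)$,
\[
h_a(\tau)=\hat h_a(\tau)-\hat h_a(\tau-\delta)+\hat h_{a-1}(\tau-\delta)-\hat h_{a-1}(\tau),
\]
and at most two terms are nonzero. By (i) and (iii) for $\hat\Phi$ we get $\kappa(\tau)\le\hat\kappa(\tau)$ if $\hat h_a(\tau)>0$, and $\kappa(\tau)\ge\hat\kappa(\tau-\delta)$ if $\hat h_{a-1}(\tau-\delta)>0$. Now suppose that $h_a(\tau)$ and $h_{a-1}(\tau-\delta')$ are positive. By \eqref{inter2}, both $\tau-\delta$ and $\tau-\delta'$ lie in $(\hat\alpha_{a-1},\hat\beta_{a-1})$. Therefore
\[
\kappa(\tau-\delta')\le\hat\kappa(\tau-\delta')\le\hat\kappa(\tau-\delta)\le\kappa(\tau).\qedhere
\]
\end{proof}

\begin{remark}\label{first}
Let $c\ge1$. Up to $\Delta$, the function $\Phi$ agrees with the one for $(n;\delta_1,\dots,\delta_n)$. So if $\Delta\ge\delta_1+\dots+\delta_n$, then $\beta_0=\delta_1+\dots+\delta_n$ and $\alpha_1=\Delta$.

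If $\Delta<\delta_1+\dots+\delta_n$ we call the type \emph{irredundant}. Then $n\ge2$, and $\bar\alpha_1-\bar\beta_0<\delta$ by induction on $n$. Hence $\beta_0=\alpha_1$. We denote this number by $\lambda$. It satisfies
\begin{equation}\label{lambda}
\lambda>\Delta,\qquad 0<\lambda-\delta<\bar\beta_0\le\bar\alpha_1<\lambda<\hat\beta_0,\qquad \hat h_0(\lambda-\delta)=\hat h_0(\lambda).
\end{equation}
\end{remark}

\section{Growth of submodules and maximal rank}\label{sec-growth}

All modules are graded, with finite-dimensional pieces, and $M^\vee$ denotes the graded $k$-dual of $M$. Since Grassmannians are complete, a lower bound for $\dim R_LV$ that holds for all subspaces $V\subset M_j$ of a given dimension is an open condition on the multiplication maps. In particular it survives extension of the field.

\begin{proposition}\label{rank}
Let $n\ge2$ and let $\psi:M\to M'$ be a homogeneous map of $R$-modules. Let $b,u,q,N$ be positive integers with $q\ge3bm$, and let $\theta>1$ satisfy $\theta^N>\dim M_{e+Nq}$. Assume that
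\[
\dim\psi(R_{bu+q}V)\ge\theta\dim V\qquad\text{for all } V\subset M_{e+iq},\ 0\le i<N .
\]
Then $g^b\psi$ is injective on $M_e$ for a general form $g$ of degree $u$.
\end{proposition}

\begin{proof}
Let $g=\sum c_\omega x^\omega$ have indeterminate coefficients, and extend scalars to $k(c)$. The Hasse derivatives $\partial^{(\nu)}$ with respect to the $c_\omega$ act on $M$ and $M'$, and they commute with the $x_i$ and with $\psi$. Let $\cD^i$ be the free $k(c)[x]$-module on the $\partial^{(\nu)}$ with $|\nu|=i$, graded by the degree in $x$. Define a $k(c)[x]$-linear map
\[
\iota:\cD^i\to\cD^{i-1}(u),\qquad \partial^{(\nu)}\mapsto\sum_\omega x^\omega\partial^{(\nu-1_\omega)} .
\]
By the Leibniz rule, $X\circ g=(g+\iota)X$ as operators.

We claim that \emph{$\iota:\cD^i_l\to\cD^{i-1}_{l+u}$ is onto if $l\ge mi$}. Let $\cM$ be the kernel of $R_u\otimes\cO\to\cO(u)$ on $\PP^m$, and let $\Gamma^i$ denote the divided power functor. Then $\iota$ is induced by the last map in the exact sequence
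\[
0\to\Gamma^i\cM\to\Gamma^iR_u\otimes\cO\to\Gamma^{i-1}R_u\otimes\cO(u)\to0 .
\]
Powers of the maximal ideal have linear resolutions, so $\cM$ has a resolution whose $p$-th term is a sum of copies of $\cO(-1-p)$. This resolution is locally split. Apply $\Gamma^i$ to the associated simplicial object (see \cite[\S8.4]{We}). We obtain a resolution of $\Gamma^i\cM$ whose $p$-th term is a sum of line bundles $\cO(-a)$ with $a\le i(p+1)$. Only $H^m$ of the term with $p=m-1$ can contribute to $H^1(\Gamma^i\cM(l))$, and it vanishes for $l\ge mi$. This proves the claim.

Let $l\ge m(i+3b)$ and $X\in\cD^{\le i}_{l+bu}$. By the claim, $X=\iota^bY$ with $Y\in\cD^{\le i+b}_l$. Also by the claim, there is a linear map $\phi$ on $\cD_l^{<i+3b}$ which raises the order by one and satisfies $\iota\phi=g$. Choose polynomials $p_1,p_2$ of degree less than $b$ with $1=\phi^bp_1(\phi)+(1+\phi)^bp_2(\phi)$. Since $\iota^b\phi^a=g^a\iota^{b-a}$ for $a\le b$, we get
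\begin{equation}\label{op}
X=g^bp_1(\phi)Y+(g+\iota)^bp_2(\phi)Y=g^bY_1+Y_2\circ g^b,\qquad Y_1\in\cD_l^{\le i+2b}.
\end{equation}

Suppose that $g^b\psi(v)=0$ with $0\ne v\in M_e$. Put $V_i=\cD^{\le2bi}_{iq}\,v\subset M_{e+iq}$. By \eqref{op}, $\psi(R_{bu+q}V_i)\subset g^b\psi(V_{i+1})$. Hence $\dim V_{i+1}\ge\theta\dim V_i$, and $\dim V_N\ge\theta^N$. This is a contradiction.
\end{proof}

In our applications $\theta$ is fixed and the dimensions are $O(d^m)$, so we may take $N=O(\log d)$. We will also have $q=O(\sqrt d)$. Thus the degrees $e+iq$ differ from $e$ by $o(d)$.

\begin{definition}
Put $\gamma=\lfloor\sqrt d\rfloor$. We say that $M$ \emph{expands by $\theta$ from $\tau$ to $\tau'$} if, whenever $j\approx\tau$, $j'\approx\tau'$ and $L=j'-j$ is a non-negative multiple of $\gamma$, all subspaces $V\subset M_j$ satisfy
\[
\dim R_LV\ge(\theta-o(1))\dim V .
\]
We say that $M$ \emph{contracts by $\theta$} if instead $\codim R_LV\le(\theta+o(1))\codim V$. Equivalently, $M^\vee$ expands by $1/\theta$ from $-\tau'$ to $-\tau$.

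Let $h$ be positive and log-concave on a bounded interval $(\alpha,\beta)$, and zero elsewhere. We call $M$ \emph{balanced with profile $h$} if:
\begin{itemize}
\item[(B1)] $M$ vanishes in the degrees outside $[\alpha,\beta]$;
\item[(B2)] some linear form acts injectively on $M$ in degree $\alpha$, and some linear form acts surjectively in degree $\beta$;
\item[(B3)] $M$ expands and contracts by $h(\tau')/h(\tau)$ from $\tau$ to $\tau'$, for all $\alpha<\tau\le\tau'<\beta$.
\end{itemize}
\end{definition}

If $M$ is balanced, then so is $M^\vee$. Note that (B3) is not empty when $\tau=\tau'$.

\begin{lemma}\label{strip}
Let $P$ be balanced with profile $h$ on $(\alpha,\beta)$. Let $W=(e_0,e_1]$ and $W'=(e_0',e_1']$ be intervals of integers with $e_i\le e_i'\le e_i+L$, where $L\in\gamma\ZZ$ and $L/d$ converges. Assume that $e_i\approx x_i$ and $e_i'\approx x_i'$, and that both integrals in
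\[
\theta=\int_{x_0'}^{x_1'}h\ \Big/\int_{x_0}^{x_1}h
\]
are positive. Let $V_e\subset P_e$ $(e\in W)$ and $V'_e\subset P_e$ $(e\in W')$ be subspaces such that $R_iV_e\subset V'_{e+i}$ whenever $i\in\gamma\ZZ$, $0\le i\le L$ and $e+i\in W'$. Then
\[
\sum\dim V'_e\ge(\theta-o(1))\sum\dim V_e,\qquad
\sum\codim V'_e\le(\theta+o(1))\sum\codim V_e .
\]
\end{lemma}

\begin{proof}
The second inequality is the first one for $P^\vee$ and the annihilators of the subspaces.

Suppose first that $[x_0,x_1']\subset(\alpha,\beta)$. Fix a residue class modulo $\gamma$. Let $\mu$ and $\mu'$ be the probability measures proportional to $h(e/d)$ on its intersections with $W$ and $W'$. The ratio $\mu'(e)/\mu(e)$ is non-decreasing in $e$, and by log-concavity so is $\mu(e-L)/\mu'(e)$. Hence the coupling of $\mu$ and $\mu'$ by quantiles is supported on pairs with $e\le e'\le e+L$. For such a pair, (B3) gives
\[
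\frac{\dim V'_{e'}}{h(e'/d)}\ge(1-o(1))\frac{\dim V_e}{h(e/d)} .
\]
Averaging over the coupling and adding up the residue classes proves the inequality.

In general we first move the subspaces away from the left end. Fix $\varepsilon>0$ and put $x_*=\max(x_0,\alpha)$. Use (B2) if $x_*=\alpha$, and (B3) otherwise. We find $\eta_1>0$ with $x_*+2\eta_1<\min(x_1,\beta)$ such that $\dim R_iV\ge(1-\varepsilon)\dim V$ whenever $V\subset P_e$, $0\le i\in\gamma\ZZ$, and $e$ and $e+i$ are within $2\eta_1d$ of $x_*d$. Let $0<\eta\ll\eta_1$, and put
\[
L_1=\min(L,\gamma\lceil\eta d/\gamma\rceil),\qquad e_*=\max(e_0,\lfloor(\alpha-\eta/2)d\rfloor),\qquad W''=(e_*+L_1,e_1].
\]
For $e\in W''$ let $V''_e=V_e+R_{L_1}V_{e-L_1}$. Let $\varphi(e)$ equal $1$ for $e/d\le x_*+\eta_1/2$ and $0$ for $e/d\ge x_*+\eta_1$, and be linear in between. Then
\[
\dim V''_e\ge(1-\varphi(e))\dim V_e+(1-\varepsilon)\varphi(e)\dim V_{e-L_1}.
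\]
Since $V_e=0$ for $e\le e_*$, it follows that $\sum\dim V''_e\ge(1-\varepsilon-O(\eta/\eta_1))\sum\dim V_e$. If $L=o(d)$, then $L_1=L$, $V''_e\subset V'_e$ and $\theta=1$, so we are done.

Otherwise take $\eta<\lim L/d$. The hypotheses hold for $W''$, $W'\cap(e_*+L_1,e_1+L-L_1]$ and $L-L_1$. Remove the degrees above $(\beta-\eta)d$ from both intervals. The first case now applies, with a ratio that tends to $\theta$ as $\eta\to0$. For small $\eta$, degrees are removed from $W''$ only if $x_1\ge\beta$. In that case $\theta\le1$, and the removed degrees satisfy $V''_e\subset V'_e$. Now let $\eta\to0$, and then $\varepsilon\to0$.
\end{proof}

\section{Koszul homology of general forms}\label{sec-Koszul}

\begin{theorem}\label{koszul}
Let $K$ be the Koszul complex of general forms of type $(n;\delta_1,\dots,\delta_r)$. For $0\le a\le c$, the module $H_a(K)$ is balanced with profile $h_a$.
\end{theorem}

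\begin{proof}
Recall that $H_a(K)=0$ for $a>c$, and that $H_a(K)_j$ is dual to $H_{c-a}(K)_{\sum d_i-n-j}$, compatibly with the module structures. If $n=1$, then $H_a(K)$ is a sum of modules $(k[x]/x^{d_1})(-e)$ with $e\approx a\Delta$, and the result is clear. So let $n\ge2$ and use induction on $r$.

Put $u=d_1$ and $\ell=x_n$, and let $\hat K$ be the Koszul complex of $f_2,\dots,f_r$. For a form $w\ne0$ put $K[w]=\hat K/w\hat K$. Then $K$ is quasi-isomorphic to $K[f_1]$, and there are exact sequences
\begin{equation}\label{tri}
0\to K[w'](-\deg w)\xrightarrow{\ w\ }K[ww']\to K[w]\to0 .
\end{equation}
Let $P^a=H_a(K[\ell])$ and $M^a=H_a(\hat K)$. By induction $P^a$ is balanced with profile $\bar h_a$, and if $c\ge1$ then $M^a$ is balanced with profile $\hat h_a$. We have
\begin{equation}\label{ses}
0\to M^a/wM^a\to H_a(K[w])\to(0:_{M^{a-1}}w)(-\deg w)\to0 .
\end{equation}
Take $w=\ell$ and $c\ge1$. We see that $\ell$ is injective on $M^a$ in degrees below $\bar\alpha_{a+1}$, and surjective in degrees above $\bar\beta_a$. Also $(0:_{M^a}\ell)=P^{a+1}(1)$ in degrees below $\hat\beta_a$.

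By semicontinuity, in proving (B3) for degrees $j,j'$ we may replace $f_1$ by any form $F$ of degree $u$ such that $H_a$ is the only homology of $K[F]$ in these two degrees.

\smallskip\noindent
\emph{Step 1: the middle part.} Take $F=\ell^u$, and let $[\tau-\delta,\tau]\subset(\bar\beta_{a-1},\bar\alpha_{a+1})$. By \eqref{tri}, $K[\ell^u]$ has only the homology $H_a$ in degree $j\approx\tau$. The powers of $\ell$ filter it with quotients $P^a_e$, $j-u<e\le j$. A subspace $V$ and the subspace $R_LV$ induce subspaces $V_e$ and $V'_e$ of these quotients. Multiplying by $\ell^{L-i}R_i$ shows that they satisfy the hypothesis of Lemma \ref{strip}. This gives (B3) when $\tau$ and $\tau'$ lie in the middle part.

If $c=0$ there are no other parts, and (B1) and (B2) are clear. From now on let $c\ge1$.

\smallskip\noindent
\emph{Step 2: maximal rank.} Let $g$ be a general form of degree $\gamma$. Let $\hat\alpha_a<x<z<\hat\beta_a$, and let $G=g^b\ell^\rho$ with $0\le\rho<\gamma$ and $\deg G\approx z-x$. \emph{Then multiplication by $G$ on $M^a$, from degree $x$ to degree $z$, is injective if $\hat h_a(x)<\hat h_a(z)$ and surjective if $\hat h_a(x)>\hat h_a(z)$.}

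In the first case $x<\bar\beta_a$, so $\ell^\rho$ is injective in degree $x$. Apply Proposition \ref{rank} with $\psi=\ell^\rho$ and with $q$ the least multiple of $\gamma$ above $3bm$. Its hypothesis follows from (B3) for $M^a$. The second case is dual.

\smallskip\noindent
\emph{Step 3: (B1) and (B2).} Let $a<c$ and let $\tau$ be slightly larger than $\beta_a$. Then $f_1$ maps onto $M^a$ in degree $\tau$. This follows from Step 2 if $\beta_a=\alpha_{a+1}$. Otherwise $\tau-\delta>\bar\beta_a$, and already $\ell^u$ is onto. As $\ell$ is surjective in all higher degrees, $M^a/f_1M^a$ vanishes above $\beta_a$. Dually, $(0:_{M^a}f_1)(-u)$ vanishes below $\alpha_{a+1}$. Now \eqref{ses} and \eqref{inter2} give (B1).

For $a\ge1$ we have $H_a(K)\subset M^{a-1}(-u)$ in degree $\alpha_a$. Since $\alpha_a-\delta<\bar\alpha_a$, the form $\ell$ is injective there. This is clear also for $a=0$. The other half of (B2) follows by duality.

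\smallskip\noindent
\emph{Step 4: the right part.} Let $\bar\alpha_{a+1}\le\tau\le\tau'<\beta_a$ and $\tau-\delta>\bar\beta_{a-1}$. The last condition is automatic if $\tau>\bar\alpha_{a+1}$. Put $\theta=h_a(\tau')/h_a(\tau)$, so $\theta\le1$. We show that $H_a(K)$ expands by $\theta$, and that it contracts by $\theta$ if $\tau>\bar\alpha_{a+1}$.

Write $M=M^a$ and $C[w]=H_a(K[w])$. Let $j\approx\tau$ and $j'=j+q\gamma\approx\tau'$. Take $F=g^{\lfloor u/\gamma\rfloor}\ell^\rho$ of degree $u$, with $g$ as in Step 2. Then $F$ is injective on $M$ in degrees slightly below $\beta_a-\delta$ by Step 2, and hence in all lower degrees because $\ell$ is. By \eqref{ses}, $H_a$ is the only homology of $K[F]$ in degrees $j$ and $j'$.

Choose numbers $x,z$ with
\[
\max(\hat\alpha_a,\tau'-\delta)<x<\bar\beta_a,\qquad \tau'<z<\hat\beta_a .
\]
For expansion we require $\hat h_a(x)<\hat h_a(z)$, and for contraction $\hat h_a(x)>\hat h_a(z)$. If $\tau<\tau'$ we take them as close as we like to the numbers in \eqref{water}. If $\tau=\tau'$ any such choice will do. Pick integers $p,b$ with $j_x=j-u+p\gamma\approx x$ and $j_z=j+b\gamma\approx z$, and write $F=g^pf$. Put
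\begin{align*}
X&=(0:_Mg^b)_j,& Y&=C[g^p]_{j_x},\\
X'&=(0:_Mg^{b-q})_{j'},& Y'&=C[g^{p-q}]_{j_x}.
\end{align*}
The natural map $M\to C[F]$, together with multiplication by $f$ on $Y$ and by $g^qf$ on $Y'$, gives maps
\[
\pi:X\oplus Y\to C[F]_j,\qquad \pi':X'\oplus Y'\to C[F]_{j'} .
\]

As in Step 1, $K[\ell^\gamma]$ has only the homology $H_a$ in the degrees $[\tau-\delta,x]$. Hence the same holds for $K[g]$, and for $K[g^p]$ in degree $j_x$. So \eqref{tri} and \eqref{ses} give an exact sequence
\[
(0:_Mf)_{j_x}\to Y\to C[F]_j\to M_j/fM_{j_x}\to0 .
\]
There is a similar one in degree $j'$, with $g^qf$ in place of $f$. Consider $G=g^bf:M_{j_x}\to M_{j_z}$. In the case of contraction $G$ is onto by Step 2, and so $\pi$ and $\pi'$ are onto. In the case of expansion $G$ is injective, and so are $\pi$ and $\pi'$. Their cokernels then embed in $M_{j_z}/GM_{j_x}$, by $g^b$ and $g^{b-q}$ respectively. Hence $g^q$ maps the first cokernel injectively to the second.

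Let $V\subset C[F]_j$, and put $U=\pi^{-1}(V)$ and $U'=\pi'^{-1}(R_{q\gamma}V)$. Since $\theta\le1$, in both cases it is enough to prove the desired estimate for $U$ and $U'$.

We filter $X\oplus Y$ by the subspaces
\[
E^v=(0:_Mg^{b-v})_j\ \oplus\ g^v\,C[g^{p-v}]_{j_x-v\gamma},\qquad v\ge0,
\]
where a summand is zero if its exponent $b-v$ or $p-v$ is not positive. Then
\begin{equation}\label{gr}
E^v/E^{v+1}\subset(0:_Mg)_{j_z-(v+1)\gamma}\oplus C[g]_{j_x-v\gamma},
\end{equation}
with the first summand present for $v<b$ and the second for $v<p$. Define $E'^v\subset X'\oplus Y'$ in the same way, using $b-q$ and $p-q$.

Let $w\in R_{i\gamma}$ with $0\le i\le\min(q,v)$. The rule $(\xi,g^vy)\mapsto(wg^{q-i}\xi,\ g^{v-i}wy)$ maps $E^v$ to $E'^{v-i}$. It lifts multiplication by $wg^{q-i}$ on $C[F]$, and on \eqref{gr} it induces multiplication by $w$ on each summand.

Now $U$ induces a subspace of \eqref{gr}. Take its intersection with the first summand and its projection to the second, and do the same for $U'$. We obtain two systems of subspaces, one in $(0:_Mg)$ and one in $C[g]$. In each of them $R_{i\gamma}$ maps the $v$-th subspace for $U$ into the $(v-i)$-th subspace for $U'$.

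Specialize $g$ to $\ell^\gamma$. By completeness of Grassmannians there are systems in $(0:_M\ell^\gamma)$ and $C[\ell^\gamma]$ with the same dimensions and the same inclusions. Filter the first module by the kernels of the powers of $\ell$, and the second as in Step 1. We arrive at two systems as in Lemma \ref{strip}. One lies in $P^{a+1}$, with limit intervals $[\tau,z]$ and $[\tau',z]$. The other lies in $P^a$, with limit intervals $[\tau-\delta,x]$ and $[\tau'-\delta,x]$.

The total dimensions of these systems are $\dim U$ and $\dim U'$. If $\tau>\bar\alpha_{a+1}$, then $\ell$ and $g$ act surjectively on $M$ from degree $j$ on. In that case \eqref{gr} is an equality, and the total codimensions are $\codim U$ and $\codim U'$. By \eqref{water}, the two ratios in Lemma \ref{strip} are as close to $\theta$ as we like. This completes Step 4.

\smallskip\noindent
\emph{Step 5: the dividing points.} Suppose that $\tau=\bar\alpha_{a+1}$ lies in $(\alpha_a,\beta_a)$. We check (B3) for $\tau'=\tau$. In this degree \eqref{ses} shows that $H_a(K)$ is an extension of $M^{a-1}(-u)$ by a quotient of $M^a$. Both contract by $1$: use (B3) for $M^a$, and (B3) or the surjectivity of $\ell$ for $M^{a-1}$. Hence $H_a(K)$ contracts by $1$. It expands by $1$ by Step 4, unless $\tau-\delta=\bar\beta_{a-1}$. In that case it is an extension of $M^{a-1}(-u)$ by $M^a$ itself, and (B3) applies to both.

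The left part and the other dividing point follow by duality. Now let $\tau<\tau'$ be arbitrary. Cut $[\tau,\tau']$ into intervals that lie in the open parts and at most two very short intervals at the dividing points. Choose the intermediate degrees congruent to $j$ modulo $\gamma$. By the uniformity noted in Notation \ref{nota}, the factors for the short intervals tend to $1$ with their length. Multiplying the estimates gives (B3).
\end{proof}

\section{General forms with base points}\label{sec-points}

For an irredundant type, Theorem \ref{koszul} leaves open whether $H_0(K)$ and $H_1(K)$ overlap in degree $\lambda$. We will see that base points move the two relevant thresholds apart.

Let $I$ be generated by forms that vanish on a reduced finite set $Z$. Let $K^Z$ be the subcomplex of their Koszul complex obtained by replacing $K_1$ with $I_ZK_1$. Then $H_0(K^Z)=R/I_ZI$. Moreover $H_1(K^Z)$ is the module of syzygies with all entries in $I_Z$, modulo the Koszul syzygies.

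Our sets $Z\subset\PP^m$ will impose independent conditions on forms of degree $\lfloor\varepsilon d\rfloor$, where $\varepsilon$ is as small as we like. We take $\varepsilon<\delta_1$, and $\varepsilon<\lambda-\Delta$ for irredundant types. Then $I_Z$ is generated in degrees below $d_1$. Also, general forms through $Z$ restrict on a hyperplane $H$ to general forms through $Z\cap H$.

\begin{lemma}\label{ci}
Let $r=n\ge2$, let $f_1,\dots,f_n$ be general forms through $Z$, and put $T=\sum d_i-n$. Then $H_1(K^Z)=0$, and $\dim(I_Z/I)_j=\dim(I_Z)_{T-j}$ for $T-j<d_1$.
\end{lemma}

\begin{proof}
The forms define $Z$ as a scheme. So $H_a(K)=0$ for $a\ge2$, and $H_1(K)=\Ext^{n-1}(R/I_Z,R)(-\sum d_i)$. This module has depth one, and its dimension in degree $j$ is $|Z|-h_Z(T-j)$. The Euler characteristic of $K$ in degree $j$ is $\dim R_{T-j}$, which gives the formula.

Locally at a point $p\in Z$, a syzygy is Koszul if and only if its entries vanish at $p$. Hence $H_1(K^Z)$ is a submodule of finite length of $H_1(K)$, and so it is zero.
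\end{proof}

\begin{proposition}\label{points}
Fix a type with $n\ge2$ and $c\ge1$, and let $\sigma>0$ be sufficiently small. Let $Z$ be a set of general points with $|Z|/d^m\to\sigma$, and take general forms of the given type through $Z$. Then $I_Z/I$ vanishes in degree $\beta_0$, and $H_1(K^Z)$ vanishes in degree $\alpha_1$.
\end{proposition}

\begin{proof}
The initial degree of $I_Z$ is at least a positive constant times $d$. Suppose first that $\Delta\ge\delta_1+\dots+\delta_n$. The first assertion follows from Lemma \ref{ci} for $f_1,\dots,f_n$. A syzygy of degree $\alpha_1=\Delta$ with entries in $I_Z$ involves only these $n$ forms, so the second follows as well. Hence we may assume that the type is irredundant. We use induction on $n$.

For $n=2$ we have $\lambda=\sum\delta_i/(r-1)$. Write $f_i=wg_i$, where $w$ is the equation of $Z$. Then $I_Z/I$ is $R/(g_1,\dots,g_r)$ shifted by $|Z|$, and $H_1(K^Z)$ is the first Koszul homology of the $g_i$ shifted by $2|Z|$. For the general forms $g_i$ the threshold is $\lambda-\sigma r/(r-1)$. As $r\ge3$, this lies strictly between $\lambda-2\sigma$ and $\lambda-\sigma$. So Theorem \ref{koszul} applies.

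Let $n\ge3$. By semicontinuity it suffices to treat one special set $Z$. Consider the types
\[
\mathcal T_i=(n;\delta_i,\dots,\delta_r),\qquad 1\le i\le c+1 .
\]
They are irredundant for $i\le c$. Fix a small $\bar\sigma>0$ for which the proposition holds for the barred types of $\mathcal T_1,\dots,\mathcal T_c$. By a diagonal argument there is an $\eta>0$ such that its conclusions hold in all degrees within $\eta$ of the stated ones, for all sequences of cardinalities with density $\bar\sigma$.

Put $\upsilon=\sigma/\bar\sigma$, which we assume to be much smaller than $\eta$. Take $v\approx\upsilon$ general hyperplanes $\ell_1,\dots,\ell_v$. Let $Z$ be the union of sets $Z_1,\dots,Z_v$ of general points on them, with cardinalities as nearly equal as possible. Each $Z_p$ imposes independent conditions in a degree $e=O(\bar\sigma^{1/(m-1)}d)$. So $Z$ does in degree $e+v$, which is small enough.

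We show by descending induction on $i$ that the following holds for $\mathcal T_i$ and this set $Z$:
\begin{quote}
$(*)$ $I_Z/I$ vanishes in degrees above $\beta_0$, and $H_1(K^Z)$ vanishes in degrees below $\beta_0$. If $i\le c$, both vanish in degree $\beta_0$ as well.
\end{quote}
For $i=c+1$ this is Lemma \ref{ci}. For $i\le c$ we renumber so that the type is $(n;\delta_1,\dots,\delta_r)$, and we assume $(*)$ for the hatted type. Put $\hat I=(f_2,\dots,f_r)$, $h=\hat h_0$, and
\[
A=R/\hat I,\qquad B=I_Z/\hat I,\qquad C=R/I_Z\hat I .
\]
Let $\ell$ be a linear form that vanishes at no point of $Z$. Then $\hat K/\ell\hat K$ is the Koszul complex of general forms, so its homology modules $P^a$ are balanced.

\smallskip\noindent
\emph{Step 1: growth.} Let $\tau\le\tau'$ and $\theta=h(\tau')/h(\tau)$. We claim:
\begin{itemize}
\item[(a)] if $0<\tau$ and $\tau'<\bar\alpha_1$, then $A$ expands and contracts by $\theta$;
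\item[(b)] if $\bar\beta_0<\tau$ and $\tau'<\hat\beta_0$, then $B$ contracts by $\theta$ and $C$ expands by $\theta$.
\end{itemize}
In the range of (a), $\ell$ is injective on $A$, and $A/\ell A=P^0$. Filter $A_j$ by the powers of $\ell$ and apply Lemma \ref{strip}, with limit intervals $[0,\tau]$ and $[0,\tau']$.

For (b), let $V$ be a subspace of $B_j$ or $C_j$. Put $V_e=\ell^{e-j}(V\cap\ker\ell^{e-j+1})$ for $j\le e\le e_1$. These are subspaces of $\ker\ell$, and
\[
\dim V=\sum_e\dim V_e+\dim\ell^{e_1+1-j}V .
\]
Define $V'_e$ in the same way from $V'=R_LV$. Multiplying by $\ell^{L-i}R_i$ shows that $R_iV_e\subset V'_{e+i}$ whenever $0\le i\le L$ and $j+L\le e+i\le e_1$.

On $B$ the form $\ell$ is surjective in the range of (b), and its kernel is a quotient of $P^1(1)$. By $(*)$, $B$ vanishes above $\hat\beta_0$. Take $e_1/d$ slightly larger than $\hat\beta_0$, and apply Lemma \ref{strip} to the preimages of the $V_e$ and $V'_e$ in $P^1(1)$. Since $h(\tau)=\int_\tau^{\hat\beta_0}\bar h_1$, letting $e_1/d$ approach $\hat\beta_0$ gives the assertion for $B$.

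For $C$, take $e_1/d$ slightly smaller than $\hat\beta_0$. By $(*)$, the kernel of $\ell$ on $C$ equals $H_1(\hat K^Z/\ell\hat K^Z)(1)$ up to degree $e_1$. This is a submodule of $P^1(1)$, because $\hat K^Z/\ell\hat K^Z$ is a subcomplex of $\hat K/\ell\hat K$ that differs from it only in homological degree one. So Lemma \ref{strip} applies to the $V_e$. The remaining term $\dim\ell^{e_1+1-j}V$ does not decrease on passing to $V'$, and $\theta\le1$. This proves (b).

\smallskip\noindent
\emph{Step 2: the hyperplanes.} Let $w=\ell_1\cdots\ell_v$. We claim that $w:A\to B$ is onto in degrees within $2\upsilon$ of $\bar\beta_0$, and that $w:A\to C$ is injective in degrees within $2\upsilon$ of $\bar\alpha_1$.

Let $J_p$ be the ideal of $Z_1\cup\dots\cup Z_p$, and let $J_0=R$. Then $J_p\cap(\ell_p)=\ell_pJ_{p-1}$. We use the proposition on the hyperplane $\ell_p$. Near $\bar\beta_0$ it gives $J_p=\ell_pJ_{p-1}+\hat I$, and hence $I_Z=wR+\hat I$.

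Near $\bar\alpha_1$, suppose that $\ell_py=\sum_{i\ge2}z_if_i$ with all $z_i\in J_p$. On the hyperplane the $z_i$ form a syzygy that vanishes on $Z_p$, so it is Koszul. After subtracting a Koszul syzygy we have $z_i\in\ell_pJ_{p-1}$. Thus $\ell_py\in J_p\hat I$ implies $y\in J_{p-1}\hat I$, and the claim follows.

\smallskip\noindent
\emph{Step 3: conclusion.} Specialize $f_1$ to $wg$, with $g$ general. By \eqref{lambda} we may assume that $\lambda-\delta<\bar\beta_0-2\upsilon$ and $\bar\alpha_1+2\upsilon<\lambda$.

Choose $\xi$ slightly below $\bar\alpha_1$ with $h(\xi)>h(\xi+\upsilon)$. Start with a subspace of $A$ in degree $\lambda-\delta$. Let it grow in $A$ up to degree $\xi$, multiply it by $w$, and let it grow in $C$ up to degree $\lambda$. By Steps 1 and 2, its dimension is multiplied, in the limit, by at least
\[
\frac{h(\xi)}{h(\lambda-\delta)}\cdot\frac{h(\lambda)}{h(\xi+\upsilon)}=\frac{h(\xi)}{h(\xi+\upsilon)}>1 .
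\]
Apply Proposition \ref{rank} with $\psi=w$ and $b=1$, choosing $q=O(\gamma)$ so that $\gamma$ divides $\deg g+q$. It shows that $f_1:A\to C$ is injective in degree $\lambda-\delta$. The same then holds in all lower degrees, since $\ell$ is injective on $A$ there.

Let $(z_i)$ be a syzygy of degree at most $\lambda$ with entries in $I_Z$. Then $f_1z_1=0$ in $C$, so $z_1\in\hat I$. Modulo Koszul syzygies we may assume $z_1=0$. The syzygy is then Koszul by $(*)$ for the hatted type, as $\lambda<\hat\beta_0$.

Dually, choose $\xi$ slightly above $\bar\beta_0$ with $h(\xi)>h(\xi-\upsilon)$. For the transpose $B^\vee\to A^\vee$ of $w$, the corresponding factor is
\[
\frac{h(\xi)}{h(\lambda)}\cdot\frac{h(\lambda-\delta)}{h(\xi-\upsilon)}>1 .
\]
So $f_1:A\to B$ is onto in degree $\lambda$. Thus $I_Z/I$ vanishes in degree $\lambda$, and hence in all higher degrees. This proves $(*)$, and with it the proposition.
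\end{proof}

The next lemma removes the base points. It involves no asymptotics.

\begin{lemma}\label{absorb}
Let $S$ be the homogeneous coordinate ring of an irreducible projective variety $X$. Let $Z\subset X$ be a reduced finite set that imposes independent conditions on $S_{d_i}$ and on $S_{j-d_i}$ for all $i$. Suppose that there are forms $f_i\in S_{d_i}$ through $Z$ with $I_j=(I_Z)_j$ and $H_1(K^Z)_j=0$. Then the Koszul complex of general forms of degrees $d_i$ in $S$ satisfies $H_0(K)_j=0$ or $H_1(K)_j=0$.
\end{lemma}

\begin{proof}
Let $N=|Z|$. Consider the irreducible family of all ordered sets $Z$ with the stated independence, together with forms through them. The hypotheses are open conditions on this family, so we may take a general member.

Evaluation on $Z$ identifies $H_0(K)_j$ with $k^N$. Let $E=H_1(K)_j$. For $p\in Z$ let $U_p\subset E^*$ be spanned by the functionals $(z_1,\dots,z_r)\mapsto z_i(p)$. Since $H_1(K^Z)_j=0$, we have $\sum_pU_p=E^*$.

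The symmetric group acts on our family by permuting the points. So the dimension $\rho(i)$ of a sum of $i$ of the $U_p$ depends only on $i$. By submodularity $\rho$ is concave. As it is integer valued, with $\rho(0)=0$ and $\rho(N)=\dim E$, we get $\rho(i)\ge\min(i,\dim E)$.

Rado's theorem \cite{Ra} says that a finite family of subspaces has linearly independent representatives if any $i$ of them span a space of dimension at least $i$. Hence there are $\phi_p\in U_p$ such that $(\phi_p):E\to k^N$ has maximal rank. Because $Z$ imposes independent conditions, there are forms $f'_i\in S_{d_i}$ with $\phi_p(z)=\sum_if_i'(p)z_i(p)$ for all $p$.

Replace $f_i$ by $f_i+yf'_i$, with $y\in k$ general. The rank of $(K_1)_j\to S_j$ increases by at least the rank of the induced map from its kernel to its cokernel, which is $\min(N,\dim E)$. The rank of $(K_2)_j\to(K_1)_j$ does not decrease. So $H_0$ or $H_1$ vanishes in degree $j$.
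\end{proof}

\section{Applications to ideals of general forms and to level algebras}\label{sec-appl}

We first recall the link between the two problems (cf.\ \cite[Section 2]{MMN}). Let $Q=R/\fc$ be an Artinian complete intersection of socle degree $T=s+D$. Then $Q_D\cong Q_s^*$. The level quotients of type $t$ and socle degree $s$ are the algebras $A=Q/(0:J)$, where $J$ is generated by $t$ independent elements of $Q_D$. Moreover
\begin{equation}\label{link}
h_A(i)=\dim J_{T-i}=h_Q(i)-h_{Q/J}(T-i).
\end{equation}
This number is the rank of the map $Q_{s-i}^t\to Q_i^*$ defined by $t$ elements of $Q_s^*$. So its general value depends only on $Q_{\le s}$. If $D>s$, then $T<2D$, and Fr\"oberg's conjecture for $Q/J$ says exactly that all these maps have maximal rank.

\begin{proof}[Proof of Theorem \ref{main}]
We first reduce to the case $d_n\le s+2$. If $d_n>s+2$, replace each $d_i$ by $\min(d_i,s+2)$, keep $s$, and adjust $D$. The new $D$ is at least $s+2$. Indeed, $D-d_n$ is unchanged if only $d_n$ is lowered, and otherwise the new $D$ is at least $2(s+1)-s$. By the preceding remarks the two instances of the conjecture are equivalent.

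Suppose that the theorem is false. Then there is a sequence of counterexamples, over varying fields, with $d:=s\to\infty$ and $d_n\le s+2$. Passing to a subsequence, we may assume that $d_i\approx\delta_i\in[0,1]$ and $D\approx\Delta=\sum\delta_i-1\ge\delta_n$. Let $p$ be the number of $\delta_i$ that are zero. Then $p\le n-2$, and
\[
(n-p;\ \delta_{p+1},\dots,\delta_n,\Delta,\dots,\Delta)
\]
is an irredundant type. Let $\lambda$ be its threshold.

By Bertini's theorem, $S=R/(f_1,\dots,f_p)$ is the coordinate ring of a smooth irreducible variety $X$ of positive dimension. In general coordinates $S$ is a free module over $R_0=k[x_1,\dots,x_{n-p}]$, with generators of degree $o(d)$, and $X\to\PP^{n-p-1}$ is generically \'etale. Let $K$ be the Koszul complex over $S$ of the remaining forms.

Specialize these forms to general forms in $R_0$. Then $K$ becomes a sum of copies of their Koszul complex over $R_0$, shifted by $o(d)$. By Theorem \ref{koszul} and semicontinuity, for general forms in $S$ the following holds. The module $H_0(K)$ vanishes in degrees above $\lambda$, the module $H_1(K)$ vanishes in degrees below $\lambda$, and for $a\ge2$ the module $H_a(K)$ vanishes in degrees up to and including $\lambda$.

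Next take $Z_0\subset\PP^{n-p-1}$ and forms in $R_0$ as in Proposition \ref{points}. Let $Z\subset X$ be the preimage of $Z_0$. It is reduced, and $I_Z=I_{Z_0}S$. Since $S$ is free over $R_0$ with generators of degree $o(d)$, the hypotheses of Lemma \ref{absorb} hold in degree $\lambda$.

We conclude that there is an $\eta>0$ with the following property. For $d\gg0$ and every $j\le(\lambda+\eta)d$, the Koszul complex of general forms has homology in degree $j$ only in position $0$ or only in position $1$. So $\dim(R/I)_j$ is the maximum of zero and the Euler characteristic of $K$ in degree $j$. This Euler characteristic is the coefficient of $z^j$ in $(1-z^D)^t\prod_i(1-z^{d_i})/(1-z)^n$. Moreover $R/I$ vanishes in some degree of this range, and then in all later degrees. Hence Fr\"oberg's conjecture holds for $d\gg0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{level}]
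By \eqref{link}, $h_A$ is largest when the generators of $J$ are general. The hypothesis of (ii) says that $D=T-s\ge d_n$, so (ii) follows from Theorem \ref{main}.

For (i), discard the generators of $\fc$ of degree greater than $s$. Complete the others to a regular sequence of length $n$ by general forms of degree $s+2$. At least two forms are added, so $D\ge s+2=d_n$. By Theorem \ref{main}, the maps $Q^t_{s-i}\to Q_i^*$ have maximal rank.
\end{proof}

\begin{remark}
The proof gives no explicit value of $s_0(n,t)$, and it does not determine the graded Betti numbers. The equality of the $t$ largest degrees is used at the start of the induction, where it ensures that in one variable each Koszul homology module lives on a single interval. Without it Theorem \ref{koszul} is false, as one sees by adding a redundant generator. So arbitrary degree sequences, and in particular the level algebras with $s\ge\sum_{i<n}(d_i-1)$, require a further idea.
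\end{remark}

\end{document}
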